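# Randomized greedy edge coloring is not asymptotically optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** In 1992 Bar-Noy, Motwani and Naor conjectured that giving each arriving edge a uniformly random available color succeeds with $(1+o(1))\Delta$ colors whenever $\Delta=\omega(\log n)$. We disprove this: with $1.097\Delta$ colors, the algorithm fails on a fixed bipartite graph with a fixed edge order. We also prove that its exact threshold against adaptive adversaries is $\frac{e}{e-1}\Delta$.

## 1. Introduction

The edges of a simple graph with $n$ vertices and maximum degree $\Delta$ arrive one at a time. *Randomized greedy* with $K$ colors, written $\mathrm{RG}_K$, gives each edge a uniformly random color of $[K]$ that is unused at both endpoints. It *fails* if there is no such color. An *oblivious* adversary fixes the graph and the order in advance. An *adaptive* adversary chooses each edge after seeing all earlier colors.

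**Conjecture** (Bar-Noy, Motwani and Naor [1]; restated in [4, 6]). If $\Delta=\omega(\log n)$, then randomized greedy with $(1+o(1))\Delta$ colors succeeds with high probability against every oblivious adversary.

### Previous results

Other online algorithms are known to achieve $(1+o(1))\Delta$ colors. Kulkarni, Liu, Sah, Sawhney and Tarnawski [7] obtained $(\frac e{e-1}+o(1))\Delta$. Blikstad, Svensson, Vintan and Wajc then obtained $(1+o(1))\Delta$, first with randomization [3] and then deterministically [4]. These results leave the conjecture about randomized greedy open.

Dudeja, Goswami and Saks [6] proved the conjecture for random edge orders. They also proved it for $n=O(\Delta)$, even against adaptive adversaries, and they record an earlier proof for trees.

The paper [4] shows that randomized greedy can fail when $\Delta=O(\log n)$. It also reports simulations, explicitly not a proof, suggesting that $\frac e{e-1}\Delta$ colors are necessary against adaptive adversaries.

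For general inputs with $\Delta=\omega(\log n)$, I know of no earlier lower bound $(1+\Omega(1))\Delta$ or upper bound $(2-\Omega(1))\Delta$ for this algorithm, against either adversary.

### New results

Put
$$\gamma_0=1-\exp\Big(-\frac{4\pi}{3\sqrt3}\Big)=0.9109\ldots,\qquad 1/\gamma_0=1.0977\ldots$$

**Theorem 1.** Fix $\gamma\in(\gamma_0,1)$. For all large $K$ there is a simple bipartite graph with a fixed edge order, maximum degree at most $\gamma K$, and $\exp(O(\log^2K))$ vertices, on which $\mathrm{RG}_K$ fails with probability at least $1-2^{-K}$.

Take $\gamma=1/1.097$ and add a disjoint star of degree $\Delta$. This gives failing instances for every $K\in[\Delta,1.097\Delta]$, with $\log n=O(\log^2\Delta)$. **The conjecture is therefore false**, even when $\Delta$ exceeds every power of $\log n$.

**Theorem 2.** Fix $\gamma\in(0,1)$, and consider adaptive adversaries restricted to maximum degree $\gamma K$, with $K$ large.

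(a) If $\gamma<1-1/e$, there is $c>0$ such that, for $n\le e^{cK}$, $\mathrm{RG}_K$ succeeds against every adversary with probability at least $1-e^{-cK}$.

(b) If $\gamma>1-1/e$, some adversary using $\exp(O(\log^2K))$ vertices makes $\mathrm{RG}_K$ fail with probability at least $1-2^{-K}$.

Thus for $\Delta=\omega(\log n)$ the critical ratio $K/\Delta$ is exactly $e/(e-1)$ against adaptive adversaries. Against oblivious adversaries it lies in $[1/\gamma_0,\ e/(e-1)]$; I do not determine its exact value.

### Method

Barbour, McVinish and Pollett [2] study an interacting occupancy process by comparing it with independent sites driven by mean-field rates. They control the error uniformly over a class of tests. We use this idea twice: for the colors at one vertex (Lemma 3), and for the vertices of a large population (Section 4.3).

The error bounds in [2] grow exponentially with time. For randomized greedy, an adversary can make this growth occur. We pass the random color imbalance of a large population through a sequence of shrinking populations, until it becomes a common bias. A tree then amplifies the bias until the algorithm fails.

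Amplifying the bias of adaptively selected stars was proposed in [4]. The constant $e/(e-1)$ appears as a stability threshold for tree recurrences in [7]. The exceptional sets of Section 5 follow [6].

## 2. Preliminaries

Constants $c,C>0$ and implied constants may depend on fixed parameters, but not on $K$, which is large. For a vector, $|z|$ is the Euclidean norm, and vector error terms are measured in this norm.

The *palette* $F_v$ is the set of colors unused at $v$, and $X_v$ is its indicator vector. We continue the process after a failure by letting both endpoints delete independent uniform colors from their own palettes. This does not change the failure probability, and it ensures that $|F_v|=K-\deg v$.

Let $Y(A,F)\in\mathbb R^K$ be the law of the color deleted from palette $A$ when it meets palette $F$. It is uniform on $A\cap F$, or on $A$ if $A\cap F=\emptyset$. Extend $Y$ bilinearly to signed measures on sets.

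For $m>0$ put $U=1-|A\cap F|/m$. Since $\mathbf 1_{A\cap F}=m(1-U)Y(A,F)$, for every $R\ge1$ we have
$$Y(A,F)=\frac{\mathbf 1_{A\cap F}}m\sum_{r<R}U^r+U^R\,Y(A,F).\tag{1}$$

Let $\lambda_k$ be the uniform law on $k$-subsets of $[K]$. Write $\chi^2(\mu\|\sigma)=\|d\mu/d\sigma-1\|^2_{L^2(\sigma)}$. We use three standard facts.

**(F1)** Suppose two Markov chains have the same starting state and run for at most $K$ steps. If their transition laws have $\chi^2$-divergence at most $x$ at every state and step, then their final laws satisfy $1+\chi^2\le(1+x)^K$. Also, $\chi^2$ is convex in its first argument.

**(F2)** If $X$ has independent Bernoulli coordinates, or is the indicator of a uniform $k$-set, then $\|\langle z,X-\mathbb EX\rangle\|_r\le C\sqrt r\,|z|$ for $r\ge1$. In the second case this follows from negative association, applied to the positive and negative parts of $z$.

**(F3)** Match two sets by a uniformly random bijection. Given the bijection, let $I_u\in[0,1]$ be independent, with the law of $I_u$ depending only on $u$ and its partner. Then $\Sigma=\sum_uI_u$ satisfies
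$$\mathbb P(|\Sigma-\mathbb E\Sigma|\ge x)\le4\exp\big(-cx^2/(\mathbb E\Sigma+x)\big).$$
To see this, apply [5, Proposition 1.1] to the conditional mean of $\Sigma$, and Bernstein's inequality given the bijection. Sampling without replacement is a special case.

## 3. A common bias leads to failure

Set $a=10^{-3}$. Let $\mu$ be a law on palettes, with indicator vector $X$ and marginal vector $w=\mathbb EX$. Call $\mu$ *regular* if
$$\min_iw_i\ge K^{-a},\qquad \|\langle z,X-w\rangle\|_3\le K^{2a}|z|\quad\text{for all }z\in\mathbb R^K.$$

Let $\Phi_k\mu$ be the palette law of a new vertex after it is joined to $K-k$ vertices with independent palettes of law $\mu$.

For comparison, give each color $i$ an independent exponential clock $E_i$ of rate $w_i$. Let $\sigma$ be the law of the set of the last $k$ colors to ring. Define $\tau$ by
$$\sum_ie^{-\tau w_i}=k.$$

**Lemma 3.** Let $\mu$ be regular and let $p_0K\le k<K$, with $p_0>0$ fixed. Let $w'$ be the marginal vector of $\mu'=\Phi_k\mu$. Then
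$$\chi^2(\mu'\|\sigma)\le K^{-0.9},\qquad |w'-e^{-\tau w}|\le K^{-0.4}.$$
If $\tau\le\tau_*:=\frac a2\log K$, then $\mu'$ is regular.

*Proof.* **Comparison with the clocks.** Fix $A$ with $|A|>k$, let $F\sim\mu$, and take $m=\sum_{i\in A}w_i\ge p_0K^{1-a}$. Then $\mathbb EU=0$ and $\|U\|_3=O(K^{3a-1/2})$. Hence
$$|\mathbb E[XU]|=|\mathbb E[(X-w)U]|\le K^{2a}\|U\|_2.$$
By (1) with $R=3$,
$$\Big|Y(A,\mu)-\frac{w\mathbf 1_A}m\Big|\le\frac{K^{2a}\|U\|_2+\sqrt K\,\|U\|_2^2}m+\|U\|_3^3=O(K^{9a-3/2}).$$
The vector $w\mathbf 1_A/m$ is the law of the next clock in $A$ to ring, and its entries on $A$ are at least $K^{-1-a}$. The divergence per step is therefore $O(K^{19a-2})$, and (F1) gives the first claim.

**Moments.** Let $S$ be the $(K-k)$-th ringing time, and put $h=K^{a-1/2}\log K$. The expected number of silent clocks at time $\tau+h$ is at most $k-c\sqrt K\log K$. At time $\tau-h$, if this is nonnegative, it is at least $k+c\sqrt K\log K$. By Hoeffding's inequality,
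$$\mathbb P(|S-\tau|>h)\le2e^{-c\log^2K}.$$
Both $\tau$ and $\mathbb ES^4$ are polynomially bounded, so $\mathbb E(S-\tau)^2=O(K^{3a-1})$.

When $|S-\tau|\le h$, the indicator $1[E_i>S]$ differs from $1[E_i>\tau]$ by at most $1[|E_i-\tau|\le h]$. The last two families each have independent coordinates, and the last has means at most $2h$. So (F2) gives
$$\|\langle z,X-e^{-\tau w}\rangle\|_{L^6(\sigma)}\le(C+2h\sqrt K)|z|\le CK^a(\log K)|z|.\tag{2}$$
By Cauchy–Schwarz and the $\chi^2$ bound, (2) also holds in $L^3(\mu')$, with a larger $C$. Recentering at $w'$ costs a factor of at most 2. This proves the moment condition for $\mu'$.

**Marginals.** Let $S_i$ be the $(K-k)$-th ringing time among the colors other than $i$. Then $\sigma(i\in F)=\mathbb Ee^{-w_iS_i}$. The time $S_i$ lies between $S$ and the next ringing time, so $\mathbb E(S_i-S)\le K^a/k$. Taylor expansion gives
$$\sigma(i\in F)=e^{-\tau w_i}-w_ie^{-\tau w_i}\,\mathbb E(S-\tau)+O(K^{3a-1}).$$
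Sum over $i$. The left side and the first term both sum to $k$, while $\sum_iw_ie^{-\tau w_i}\ge kK^{-a}$. Hence $\mathbb E(S-\tau)=O(K^{4a-1})$, and
$$|\mathbb E_\sigma X-e^{-\tau w}|=O(K^{4a-1/2}).$$
By (2) and Cauchy–Schwarz, $|w'-\mathbb E_\sigma X|\le K^{2a-0.45}$. This proves the second claim.

Finally, if $\tau\le\tau_*$ then $w'_i\ge K^{-a/2}-K^{-0.4}\ge K^{-a}$. ∎

A *layered tree* is a rooted tree in which vertices at the same depth have the same number of children. Its edges are presented level by level, starting at the leaves.

**Lemma 4.** Fix $0<p'<p<1/e$. Let $\mu$ be regular and supported on sets of size at least $k=\lfloor pK\rfloor$. Suppose that $H,L\subset[K]$ satisfy
$$\Lambda:=\log\frac{\min_Hw}{\max_Lw}\ge K^{-0.6},$$
and that one of the following holds.

- (A) $p=0.1$ and $|H|,|L|\ge0.3K$.
- (B) $|H|=\lfloor K/2\rfloor$, $L=[K]\setminus H$, and $\mu$ is invariant under permutations preserving $H$.

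Then there is a layered tree of depth at most $C(p,p')\log K$, with at most $(1-p')K$ children per vertex, with the following property. If its leaves start with independent palettes of law $\mu$, then $\mathrm{RG}_K$ fails with probability $1-o(1)$.

*Proof.* Put $\mu_0=\mu$ and $\mu_{r+1}=\Phi_k\mu_r$, and let $\tau_r$ be the value of $\tau$ in this step.

**Step 1: $\tau_r>\tau_*$ for some $r=O(\log K)$.** Up to and including the first such $r$, the law $\mu_r$ is regular. Consider a step with $\tau\le\tau_*$, and write $x=\min_Hw$ and $y=\max_Lw$.

Discard from $H$ and $L$ all colors with $|w'_i-e^{-\tau w_i}|>K^{-0.7}$. By Lemma 3 there are at most $K^{0.6}$ of them. In case (B) there are none, because the errors are constant on $H$ and on $L$. Now exchange the names of $H$ and $L$. Since $e^{-\tau w_i}\ge K^{-a/2}$, the new gap satisfies
$$\Lambda'\ge\tau(x-y)-K^{-0.65}.$$
We claim that $\tau(x-y)\ge(1+c)\Lambda$.

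In case (A), both sets keep size at least $0.29K$ for $O(\log K)$ steps. From $|L|e^{-\tau y}\le k$ we get $\tau y\ge\log2.9>1$. Hence $\tau(x-y)=\tau y(e^\Lambda-1)\ge(\log 2.9)\Lambda$.

In case (B), $e^{-\tau x}+e^{-\tau y}=2e^{-\ell}$ with $\ell=\log(1/p)+o(1)\ge1+c$. Put $s=\tau(x-y)/2$ and $m=\tau(x+y)/2$, so that $m=\ell+\log\cosh s$. The inequality $\tanh t\le t$ implies $(t\coth t)'\le\tanh t$. Integrating gives
$$s\coth(s/\ell)\le\ell+\log\cosh s=m.$$
Therefore $\Lambda=2\operatorname{artanh}(s/m)\le2s/\ell$, as claimed.

So $\Lambda$ grows geometrically. Regularity forces $\Lambda\le a\log K$, which completes Step 1.

**Step 2: three more levels force failure.** Let $\nu=\mu_r$ for the first $r$ with $\tau_r>\tau_*$, and let $w$ be its marginal vector. Put $\eta=(p-p')/4$. Any vector in $[0,1]^K$ with sum at least $k$ has at least $k-\eta K$ entries of size at least $\eta$.

Let $k'=\lceil\sum_ie^{-\tau_*w_i}\rceil$, so that $k\le k'<K$. The time associated with $\nu'=\Phi_{k'}\nu$ lies in $[\tau_*-1,\tau_*]$, because decreasing $\tau_*$ by 1 increases the sum by at least $kK^{-a}$. So $\nu'$ is regular. Its marginal vector has:

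- at least $k-\eta K$ entries of size at most $K^{-a\eta/3}$, namely those with $w_i\ge\eta$;
- a set $Q$ of at least $k-\eta K$ entries of size at least $\eta$.

Let $k''=\lceil p'K\rceil$, so that $k-\eta K\ge k''+2\eta K$. Run the clocks of $\nu'$ until time $K^{a\eta/4}$. Except with probability $K^{-\omega(1)}$, every clock in $Q$ has rung and more than $k''$ clocks are silent. By the $\chi^2$ bound, a palette of law $\nu''=\Phi_{k''}\nu'$ avoids $Q$ except with probability $K^{-\omega(1)}$.

Finally, join a root to $K-k''$ vertices of law $\nu''$. With probability $1-o(1)$ all their palettes avoid $Q$. Since $K-k''>K-|Q|$, some edge fails. ∎

**Proof of Theorem 2(b).** Choose $1-\gamma<p'<p<1/e$. Let $k=\lfloor pK\rfloor$ and $H=[\lfloor K/2\rfloor]$. The adversary presents disjoint stars with $K-k$ edges and keeps the centers with $|F\cap H|\ge k/2+\sqrt K$. By the hypergeometric central limit theorem, each center is kept with probability at least $c$.

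The kept palettes are independent, and their law has bounded density with respect to $\lambda_k$. By (F2) and symmetry this law is regular, and it satisfies (B) with $\Lambda\ge cK^{-1/2}$.

A total of $K^{O(\log K)}$ stars supplies the leaves for Lemma 4 with probability $1-o(1)$. Repeat the whole construction $K$ times independently. ∎

## 4. Creating a common bias obliviously

**Proposition 5.** Fix $\gamma\in(\gamma_0,1)$ and $C_0\ge1$. There is a random edge-ordered simple bipartite graph, independent of the algorithm's choices, with maximum degree at most $\gamma K$ and $\exp(O(\log^2K))$ vertices, that has the following property.

One side contains a designated set $V$ of at least $\exp(C_0\log^2K)$ vertices, each of degree at most $K/2$. With probability at least $0.8$, the empirical law of the palettes in $V$ satisfies the hypotheses of Lemma 4(A).

**Proof of Theorem 1.** Take $p=0.1$ and $p'=0.095$. List all layered trees within the depth and degree bounds of Lemma 4. Together they have $K^{O(\log K)}$ leaves. Identify these leaves with distinct uniformly random vertices of $V$, and present the trees after the graph of Proposition 5. The resulting graph is simple and bipartite, with maximum degree at most $\gamma K$.

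Condition on the palettes in $V$. If $C_0$ is large, the leaf palettes are within total variation distance $o(1)$ of independent samples from their empirical law. So the algorithm fails with probability at least $0.8-o(1)$.

By averaging, some fixed instance has failure probability at least $1/2$. Take $K$ disjoint copies of it. ∎

The rest of this section proves Proposition 5.

### 4.1 A transfer matrix

Fix $\ell$ with $4\pi/(3\sqrt3)<\ell<\log\frac1{1-\gamma}$. For a large fixed integer $q$, put
$$\theta=1+\frac1q,\quad J=\Big\lfloor\frac\ell{\log\theta}\Big\rfloor,\quad j^*=J-1-j,\quad\alpha=\frac{1+\theta^{-2}}2,\quad\beta=\frac{1-\theta^{-2}}2.$$
Define a nonnegative matrix $M$ on the states $(\pm,j)$, $1\le j\le J-1$, by
$$(Mz)_{\pm,j+1}=\alpha z_{\pm,j}+\beta z_{\mp,j^*}\quad(0\le j\le J-2),\qquad z_{\pm,0}:=0.$$
Write $\star$ for the state $(+,1)$.

**Lemma 6.** For large $q$ there is $g>\theta^{-1/2}$ such that $\|M^r\|\le Cg^r$ for all $r\ge0$. Moreover, any $2J+1$ consecutive nonnegative integers include an $r$ with $(M^r)_{\star\star}\ge cg^r$.

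*Proof.* Write $\alpha+\beta e^{\mathrm i\phi}=ge^{\mathrm i\omega}$. The quantity $(J-1)\omega+\phi$ vanishes at $\phi=0$. At $\phi=\pi/3$ it tends to $\ell\sqrt3/2+\pi/3>\pi$ as $q\to\infty$. Choose $\phi\in(0,\pi/3)$ at which it equals $\pi$.

Then $\sin(\omega j^*)=\sin(\omega j+\phi)$. It follows that $z_{\pm,j}=\sin(\omega j)$ is a positive eigenvector with eigenvalue $g$, which gives $\|M^r\|\le Cg^r$. By the AM–GM inequality,
$$g^2\ge\alpha^2+\alpha\beta+\beta^2=\frac{3+\theta^{-4}}4>\theta^{-1}.$$

The positive eigenvector also shows that row $\star$ of $M^r$ has an entry of size at least $cg^r$. State $(\pm,j)$ feeds $(\mp,J-j)$, and it feeds $(\pm,j+1)$ if $j\le J-2$. Hence $M$ is irreducible, and every state is reached from $\star$ within $2J$ steps. The last claim follows. ∎

### 4.2 The construction

Let $G=\theta g$, so that $G^2>\theta$. Put
$$T=\lceil C_1\log^2K\rceil,\qquad N_0=\lceil G^{2T}K^{1.1}\rceil,\qquad N_{t+1}=\lfloor N_t/\theta\rfloor.$$
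Then $N_t=N_0\theta^{-t}+O(1)$. Choose $C_1$ so that $N_T\ge\exp(C_0\log^2K)$. Also put
$$B_j=q^{j^*}(q+1)^j,\qquad D=\Big\lfloor\frac K{(q+1)^J}\Big\rfloor,\qquad k_0=K,\qquad k_{j+1}=k_j-DB_{j^*}.$$
Telescoping gives
$$k_j=(q+1)DB_{j^*}+O(1)\quad(j<J),\qquad K-k_J\le(1-\theta^{-J})K\le\gamma K.\tag{3}$$

The graph has sides $+$ and $-$, and is built in rounds $t=0,\dots,T-1$. At the start of round $t$, each side has one *cohort* of each age $j=0,\dots,J-1$. A cohort of age $j$ consists of $B_j$ *blocks* of $N_t$ vertices, all with palette size $k_j$. Cohorts of age 0 consist of new vertices. In round 0, the older cohorts consist of centers of disjoint stars.

In each round, cohort $(+,j)$ is paired with cohort $(-,j^*)$, and each pair performs $D$ *sweeps*. A sweep goes, in a fixed order, through all pairs consisting of one block from each cohort. For each such pair it presents a uniformly random perfect matching between the two blocks. If two matched vertices are already adjacent, we instead give each a new pendant edge. This keeps the graph simple.

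After the round, cohorts of age $J-1$ retire. Every other cohort moves from age $j$ to age $j+1$. It is split uniformly at random into $B_{j+1}=\theta B_j$ blocks of size $N_{t+1}$, and the $O(1)$ leftover vertices retire.

Let $V$ be cohort $(+,1)$ at the start of round $T$. The size and degree claims of Proposition 5 follow from these choices and (3).

We use the scales
$$x_t=G^tN_0^{-1/2},\qquad\delta_t=K^{0.52}x_t,\qquad\varepsilon_t=K^3N_t^{-1/2},$$
all nondecreasing in $t$. Within a round we drop the subscript $t$. We have
$$x_T\asymp K^{-0.55},\qquad\delta\le K^{-0.03},\qquad N^{-1/2}\le Cx.$$
Since $\log N\asymp\log^2K$, each of $\varepsilon^2$, $\varepsilon\delta$, $N^{-0.9}$ and $e^{-cK}$ is at most $\delta K^{-\omega(1)}$. We call such terms *negligible*.

### 4.3 Comparison with independent vertices

Consider a block with palette size $k$ and empirical palette law $\mu$. Its *bias* is
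$$b=\mathbb E_\mu X-(k/K)\mathbf 1.$$
For a palette $F$, define the Markov operator
$$P_F\psi(A)=\sum_{i\in A}Y_i(A,F)\,\psi(A\setminus\{i\}),$$
and put $P_\nu=\int P_F\,d\nu(F)$.

Each block has a *shadow law* $\rho$, which describes a vertex meeting independent samples from the partner blocks. It is defined as follows.

- New and initial blocks have $\rho=\lambda_k$.
- A matching with a block of empirical law $\mu'$ replaces $\rho$ by $\rho P_{\mu'}$.
- After a split, each new block receives the average of the shadows in its cohort.

Put $f=d\rho/d\lambda_k-1$, and write $\|f\|$ for its $L^2(\lambda_k)$ norm.

Define a class $\mathcal T_k$ of test functions on $k$-sets recursively, with $\mathcal T_0=\emptyset$. It consists of:

1. the functions $A\mapsto Y_i(A,F)$ and $A\mapsto Y_i(F,A)$, for all $i$ and all nonempty $F$;
2. all products of at most $K$ factors of the form $\mathbf 1_A(i)$ or $\mathbf 1_A(i)-k/K$;
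3. all $P_F\psi$ with $\psi\in\mathcal T_{k-1}$.

These functions are bounded by 1, and $|\mathcal T_k|\le e^{O(K^2)}$. For a signed measure $\nu$ put $\|\nu\|_*=\max_{\psi\in\mathcal T_k}|\nu(\psi)|$. By item 3, no operator $P_{\mu'}$ increases this norm.

**Lemma 7.** With probability $1-o(1)$, every block always satisfies $\|\mu-\rho\|_*\le\varepsilon$.

*Proof.* Given the past, the expected empirical law after a matching is within $O(K/N)$ of $\mu P_{\mu'}$ in total variation. This is because each vertex has at most $K$ earlier neighbors. After a split, the expected law of a new block is the cohort average.

Apply (F3) and a union bound over $\mathcal T_k$. Except with probability $e^{-cK^3}$, an operation adds at most $K^{3/2}N^{-1/2}$ to the largest error in a cohort. A cohort undergoes $O(K)$ operations, and there are $O(KT)$ operations in all. ∎

Call the history *good* as long as every block has satisfied $\|\mu-\rho\|_*\le\varepsilon$ and $|b|\le\delta$, with the values for the round in question. Primes will refer to a second block. Write $\lambda=\lambda_k$ and $\lambda'=\lambda_{k'}$.

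**Lemma 8.** During a good history, every block has $\|f\|\le C(\delta+K^2\varepsilon)$. Any two blocks satisfy
$$Y(\mu,\mu')=\frac{\mathbf 1}K+\frac bk+\frac{b'}{k'}+O(\delta K^{-1.03}),\tag{4}$$
$$(\mu\otimes\mu')(|A\cap F|\le1)\le N^{-0.9}.\tag{5}$$

*Proof.* **The kernel of a block.** By symmetry, $Y(A,\lambda')=\mathbf 1_A/|A|$. We claim that, for all $A$ with $|A|\ge k_J$,
$$|Y(A,\mu'-\lambda')|\le Cs'/K,\qquad s':=|b'|+K^{-1/2}\|f'\|+K^2\varepsilon.\tag{6}$$

Replacing $\mu'$ by $\rho'$ costs at most $\sqrt K\varepsilon$. The bias $\tilde b$ of $\rho'$ satisfies $|\tilde b|\le|b'|+\sqrt K\varepsilon$. Put $p'=k'/K$ and $m=p'|A|$, and integrate (1), with $R=3$, against $f'\,d\lambda'$. By (F2), every fixed $L^r(\lambda')$ norm of $U$ is $O(K^{-1/2})$. The terms are bounded as follows.

- The term $r=0$ has norm at most $|\tilde b|/m$.
- In the term $r=1$, write $\mathbf 1_F=p'\mathbf 1+(\mathbf 1_F-p'\mathbf 1)$. The first part contributes at most $|\tilde b|/m$. The second contributes $O(K^{-3/2}\|f'\|)$, by testing against a unit vector and using Hölder's inequality and (F2).
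- The term $r=2$ and the remainder are $O(K^{-3/2}\|f'\|)$, by Cauchy–Schwarz.

This proves (6).

**The shadows.** A shadow is a mixture of final laws of deletion chains started at $[K]$. Each step of such a chain is either a uniform deletion or uses $Y(\cdot,\mu')$ for an earlier partner block. By (6), that step has divergence $O(s'^2/K)$ from uniform deletion. So (F1) gives $\|f\|\le C'\max s'$, provided that $\max s'\le1$.

Suppose all earlier blocks had $\|f'\|\le2C'(\delta+K^2\varepsilon)$. Then $\max s'\le2(\delta+K^2\varepsilon)$ for large $K$, so the current block satisfies the same bound. The first claim follows by induction.

**Linearization.** We have $Y(\lambda,\lambda')=\mathbf 1/K$ and $Y(\lambda,F)=\mathbf 1_F/k'+O(e^{-cK})$. By bilinearity,
$$Y(\mu,\mu')=\frac{\mathbf 1}K+\frac bk+\frac{b'}{k'}+Y(\mu-\lambda,\mu'-\lambda')+O(e^{-cK}).$$
Put $\nu=\mu-\rho$ and $\nu'=\mu'-\rho'$. The bilinear term equals
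$$Y(\rho-\lambda,\mu'-\lambda')+Y(\nu,\rho'-\lambda')+Y(\nu,\nu').$$
By (6), the first summand has norm at most $C\|f\|s'/K$. Up to negligible terms this is $O(\delta^2/K)=O(\delta K^{-1.03})$. The second has norm at most $\sqrt K\varepsilon\|f'\|$, which is negligible.

For the third summand, use (1) with $m=kk'/K$ and the even integer $R=2\lceil2\log N/\log K\rceil=O(\log K)$. Here
$$U=-\frac1m\sum_i\Big(\mathbf 1_A(i)-\frac kK\Big)\Big(\mathbf 1_F(i)-\frac{k'}K\Big),\qquad\frac Km\le C.$$
Expand the powers of $U$ and use the tests in item 2. For $r\le R$, the integrals of $U^r$ and of $\mathbf 1_{A\cap F}(i)U^r$ against $\nu\otimes\nu'$ are then at most $C^r\varepsilon^2$ in absolute value.

Since $U^R\ge0$ and $\mu\otimes\mu'=\nu\otimes\nu'+\rho\otimes\mu'+\mu\otimes\rho'-\rho\otimes\rho'$, the remainder in (1) satisfies
$$|(\nu\otimes\nu')(U^RY_i)|\le\big((\mu+\rho)\otimes(\mu'+\rho')\big)(U^R)\le C^R\varepsilon^2+2(\rho\otimes\mu'+\mu\otimes\rho')(U^R).$$
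For each fixed $F$, Cauchy–Schwarz and (F2) give
$$\rho(U^R)\le2(CR/K)^{R/2}\le K^{-R/4}\le1/N.$$
The same bound holds for $\rho'$ with $A$ fixed. As $C^R=N^{o(1)}$, we conclude that $|Y(\nu,\nu')|\le N^{-1+o(1)}$, which is negligible. This proves (4).

We have also shown that $(\mu\otimes\mu')(U^R)\le N^{-1+o(1)}$. When $|A\cap F|\le1$ we have $U^R\ge1/2$, so (5) follows. ∎

### 4.4 The linear recursion

For a block put $y=Nb$. In a matching, let $\xi$ and $\xi'$ be the increments of $y$ and $y'$ minus their conditional means. During a good history, (4) gives
$$y\ \longmapsto\ y-\frac yk-\frac{y'}{k'}+\xi+O(N\delta K^{-1.03}).\tag{7}$$
The pendant replacements change the mean by only $O(K)$, which is included in the error.

By (4), the expected number of vertices in the block that lose color $i$ is $(1+o(1))N/K$. So (F3) gives, conditionally on the past,
$$\|\xi_i\|_r\le C_r\sqrt{N/K}\quad\text{for each fixed }r.\tag{8}$$

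If the history ceases to be good, redefine each later pair $\xi=\xi'$ to be a fresh vector of independent centered Gaussians of variance $N/K$. This is only a device for the analysis. It makes (8) hold at all times.

Now let $\bar y,\bar y'$ be the sums of $y$ over two paired cohorts, of ages $j$ and $j^*$. Consider sweep $s\in\{0,\dots,D-1\}$ during a good history. Each block of the first cohort is used $B_{j^*}$ times, and by (3) it has palette size $B_{j^*}((q+1)D-s)+O(1)$. The same holds for the second cohort with $B_j$ in place of $B_{j^*}$.

By (8), with probability $1-o(1)$ every noise vector has $|\xi|\le K^{0.01}\sqrt N$. Then each $y$ changes by $O(N\delta K^{-1/2})$ within a sweep. Summing (7) over the sweep shows that both $\bar y$ and $\bar y'$ change by
$$-\frac{\bar y+\bar y'}{(q+1)D-s}+O(N\delta K^{-1.03}),$$
plus their respective noises.

The linear part preserves $\bar y-\bar y'$. Over the round, it multiplies $\bar y+\bar y'$ by
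$$\prod_{s<D}\Big(1-\frac2{(q+1)D-s}\Big)=\theta^{-2}+O(1/K).\tag{9}$$

Let $z_{\pm,j}(t)\in\mathbb R^K$ be $\pm\bar y$ for cohort $(\pm,j)$ at the start of round $t$. We have shown that
$$z(t+1)=Mz(t)+\Xi_t+O(N_t\delta_tK^{-0.03}).$$
Here $\Xi_t$ is the noise of round $t$, propagated through the linear parts of the remaining sweeps. It is a combination of $O(K)$ martingale differences with bounded deterministic coefficients. By (8) and Burkholder's inequality, each coordinate of $\Xi_t$ has conditional $L^r$ norm $O(\sqrt{N_t})$.

Since $N_tx_t\asymp g^t\sqrt{N_0}$, Lemma 6 yields
$$z(t)=M^tz(0)+\sum_{r<t}M^{t-1-r}\Xi_r+O\big(TK^{0.49}N_tx_t\big).\tag{10}$$

**The history stays good with probability $1-o(1)$.** Use (8), Burkholder's inequality, (F3), and Markov's inequality with a large fixed exponent. With probability $1-o(1)$, all the following vectors have norm at most $K^{0.51}\sqrt N$:

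- the initial block sums $y$;
- every $\Xi_t$;
- every partial sum of a block's noises within a round;
- the deviation of each new block's $y$ from its conditional mean at a split.

Assume these bounds, the bound on individual noises above, and the conclusion of Lemma 7. Suppose the history has been good so far, and that the current round is $t$.

We have $\sqrt{N_r}\le\theta^{-r/2}\sqrt{N_0}$ and $g>\theta^{-1/2}$. So the sum in (10) is dominated by a geometric series, and $|z(t)|=O(K^{0.51}N_tx_t)$. Every block therefore starts round $t$ with $|y|=O(K^{0.51}N_tx_t)$.

The round has $O(K)$ steps of the form (7), with coefficients $O(1/K)$. By the discrete Gronwall inequality, the same order of bound holds through the next step. Thus $|b|=O(K^{0.51}x_t)<\delta_t$, and there is no first violation.

### 4.5 The final bias separates the colors

Fix colors $i\ne i'$, and let $e_i$ denote a coordinate vector. Define a martingale indexed by rounds:
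$$W_t=\Big\langle e_i-e_{i'},\ \Big(M^Tz(0)+\sum_{r<t}M^{T-1-r}\Xi_r\Big)_\star\Big\rangle.$$
Put $v_t=g^{T-t}\sqrt{N_t}$. Then $v_t\asymp\kappa^tv_0$, where $\kappa=(g\sqrt\theta)^{-1}<1$. Conditionally on the history at the start of round $t$,
$$\|W_{t'}-W_t\|_4\le Cv_t\qquad(t\le t'\le T).\tag{11}$$

**A lower bound on the variance.** Consider a matching in round $r$ between cohorts $(+,0)$ and $(-,J-1)$. The second cohort retires after this round, so the matching contributes only to component $\star$ of $\Xi_r$. Its contribution is
$$\tfrac{1+d}2\,\xi-\tfrac{1-d}2\,\xi',$$
where $d\in[c,1]$ is a partial product from (9).

Given the matching, its edges are colored independently. An edge whose endpoint palettes satisfy $|A\cap F|\ge2$ deletes the same color at both ends. The events that this color is $i$ and that it is $i'$ are negatively correlated. So, in the direction $e_i-e_{i'}$, this edge contributes variance at least $d^2Y_i(A,F)/2$.

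Averaging over the matching and using (4) and (5) gives conditional variance at least $cN_r/K$. The substitute Gaussian noises satisfy the same bound.

There are at least $D$ such matchings in a round, and martingale differences are orthogonal. Hence round $r$ adds variance at least $c\,(M^{T-1-r})_{\star\star}^2N_r$ to $W$. By Lemma 6, for $h\ge2J+1$ and $t+h\le T$, the conditional variance of $W_{t+h}-W_t$ is at least $cv_t^2$.

**Anticoncentration.** Together with (11), this gives the conditional bounds
$$\mathbb EW_{t+h}^2\ge W_t^2+cv_t^2,\qquad\mathbb EW_{t+h}^4\le C(W_t^2+v_t^2)^2.$$
By the Paley–Zygmund inequality, $|W_{t+h}|\ge c_1v_t$ has conditional probability at least $c_1$, where $c_1>0$ does not depend on $h$. By (11),
$$\mathbb P(|W_T-W_{t+h}|\ge c_1v_t/2)\le C\kappa^{2h}.$$

Apply both bounds at $t=0,h,\dots,(I-1)h$. For some $c_2=c_2(I,h)>0$,
$$\mathbb P(|W_T|<c_2v_0)\le(1-c_1)^I+CI\kappa^{2h}.$$
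Choose the constant $I$, and then the constant $h$, so that the right side is at most $0.01$. By Markov's inequality, with probability at least $0.9$ there are at most $0.1K^2$ ordered pairs $(i,i')$ with $|W_T|<c_2v_0$.

**Conclusion.** Suppose this event holds, together with the events of Section 4.4. The marginal vector of the palettes in $V$ is
$$w=\frac{k_1}K\mathbf 1+\frac{z_\star(T)}{B_1N_T},$$
and $v_0/N_T\asymp x_T\asymp K^{-0.55}$.

The error in (10) changes $w$ by a vector of norm $o(\sqrt K\,x_T)$. It therefore changes all but $o(K)$ coordinates by $o(x_T)$. So, for some $c_3>0$, at most $0.11K^2$ ordered pairs satisfy $|w_i-w_{i'}|\le c_3K^{-0.55}$.

Let $H$ and $L$ consist of the $\lceil0.3K\rceil$ colors with the largest and the smallest values of $w_i$. The remaining colors form more than $0.15K^2$ ordered pairs. Hence
$$\min_Hw-\max_Lw\ge c_3K^{-0.55},$$
which gives $\Lambda\ge K^{-0.6}$.

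It remains to check regularity. Every $w_i$ equals $k_1/K+o(1)$. For each block of $V$, the tests in item 2, Lemma 8 and (F2) give
$$\mathbb E_\mu\big\langle z,X-\tfrac{k_1}K\mathbf 1\big\rangle^4\le\mathbb E_\rho\big\langle z,X-\tfrac{k_1}K\mathbf 1\big\rangle^4+\varepsilon K^2|z|^4\le C|z|^4.$$
Averaging over the blocks and recentering shows that the empirical law of $V$ is regular. This proves Proposition 5, and with it Theorem 1. ∎

## 5. The upper bound

We prove Theorem 2(a). Put $p=1-\gamma>1/e$ and $p_v=|F_v|/K\ge p$. Choose $\eta\in(0,1/2)$ and $\kappa\in(0,1)$ with
$$\kappa^2=\frac{\log(1/p)}{1-2\eta}.$$

Call a state *balanced* if all distinct nonadjacent vertices $u,v$ satisfy
$$|F_u\cap F_v|\ge(1-\eta)Kp_up_v.$$
No edge can fail in a balanced state. Stop the process at the first unbalanced state. We show that, with the required probability, no such state is reached. Implied constants in this section depend only on $p$ and $\eta$.

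**Martingales.** When $uv$ arrives, put $h_{uv}=-\log(1-1/|F_u\cap F_v|)$. Define
$$H_v(i)=\sum_uh_{uv}X_u(i),\qquad Q_v(i)=X_v(i)e^{H_v(i)}.$$
The sum is over the neighbors of $v$ so far. In all such sums, quantities belonging to $u$ are evaluated just before the edge $uv$ is colored. Balance gives $h_{uv}=O(1/K)$ and
$$\sum_uh_{uv}p_u\le\frac{1+o(1)}{1-\eta}\sum_{d<\deg v}\frac1{K-d}\le\kappa^2.\tag{12}$$
In particular, $H_v(i)=O(1)$.

Each $Q_v(i)$ is a martingale with initial value 1. Indeed, a color of $F_u\cap F_v$ survives the edge $uv$ with probability $e^{-h_{uv}}$, and for all other colors $Q_v(i)$ is unchanged.

For $S\subset[K]$, the martingale $Q_v(S)=\sum_{i\in S}Q_v(i)$ changes only at edges incident to $v$, and by $O(1)$ each time. Similarly, $\sum_iQ_u(i)Q_v(i)$ is a martingale with increments $O(1)$, if we freeze it just before $uv$ is colored. This holds because any other edge changes at most one of the two factors.

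Fix a small $\zeta>0$, to be chosen below. If $(\log n)/K$ is small enough in terms of $\zeta$, Azuma's inequality and a union bound show that, with probability $1-e^{-\Omega(\zeta^2K)}$,
$$|Q_v([K])-K|\le\zeta K,\qquad\Big|\sum_iQ_u(i)Q_v(i)-K\Big|\le\zeta K\tag{13}$$
at all times, for all $v$ and all distinct nonadjacent $u,v$.

**Exceptional vertices.** Let $\mathcal E(S)$ be the set of vertices $v$ for which $|Q_v(S)-|S||$ ever exceeds $\zeta K$.

Fix $S$, distinct vertices $v_1,\dots,v_L$, and $L$ signs. Freeze each $Q_{v_l}(S)-|S|$ when its absolute value first exceeds $\zeta K$, and add these martingales with the chosen signs. The sum has at most $LK$ active steps, each of size $O(1)$. It therefore exceeds $L\zeta K$ with probability at most $e^{-c\zeta^2LK}$.

There are at most $2^K(2n)^L$ choices. Take $L=L(\zeta)$ to be a large constant, and $(\log n)/K$ small. Then, with probability at least $1-e^{-K}$,
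$$|\mathcal E(S)|<L\quad\text{for every }S\subset[K].\tag{14}$$
From now on we assume (13) and (14). The rest of the proof is deterministic.

**Contraction.** Put $x_v(S)=|F_v\cap S|/(p_v|S|)\le1/p$. Let $\mathrm{osc}(s)$ be the supremum of
$$\big|\sqrt{x_v(S)}-\sqrt{x_v(S')}\big|$$
over all states up to and including the last, all $S,S'$ of size at least $sK$, and all $v\notin\mathcal E(S)\cup\mathcal E(S')$. An empty supremum is 0.

Let $\zeta\le s'\le s<1/4$, and fix any vertex $v$ and any time. Let $S_+$ and $S_-$ consist of the $\lceil s'K\rceil$ colors with the largest and the smallest values of $H_v$. The averages of $H_v$ over these sets are
$$H_\pm=\sum_uh_{uv}p_u\,x_u(S_\pm).$$
Every color outside $S_+\cup S_-$ has $H_v(i)\in[H_-,H_+]$.

The graph is simple, so at most $2L$ terms of these sums have $u\in\mathcal E(S_+)\cup\mathcal E(S_-)$. The triangle inequality in $\ell^2$ and (12) give
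$$\sqrt{H_+}-\sqrt{H_-}\le\kappa\,\mathrm{osc}(s')+O(\sqrt{L/K}).\tag{15}$$

If $|S|\ge sK$ and $v\notin\mathcal E(S)$, then $\sum_{i\in F_v\cap S}e^{H_v(i)}=|S|+O(\zeta K)$. Consequently
$$\frac{e^{-H_+}}{p_v}-O(s'/s)\le x_v(S)\le\frac{e^{-H_-}}{p_v}+O(s'/s).$$
The function $t\mapsto p_v^{-1/2}e^{-t^2/2}$ has Lipschitz constant $(ep_v)^{-1/2}\le1$. Taking square roots and using (15), we obtain
$$\mathrm{osc}(s)\le\kappa\,\mathrm{osc}(s')+O(\sqrt{s'/s})+O(\sqrt{L/K}).\tag{16}$$

Fix a small $\beta>0$. Choose $I$ with $\kappa^{I-1}\le\sqrt\beta$, and set $\zeta=\beta^I$. Iterating (16) along $\beta,\beta^2,\dots,\beta^I$ gives $\mathrm{osc}(\beta)=O(\sqrt\beta)$ for large $K$.

**Conclusion.** Apply (15) with $s'=\beta$. For every $v$, the values $e^{H_v(i)}$ lie in an interval of length $O(\sqrt\beta)$ for all but $O(\beta K)$ colors. The first estimate in (13) shows that these values equal $1/p_v+O(\sqrt\beta)$. The second estimate in (13) then gives
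$$\frac{|F_u\cap F_v|}{p_up_v}=K+O(\sqrt\beta\,K)$$
for all distinct nonadjacent $u,v$.

Take $\beta$ small in terms of $p$ and $\eta$. Then every state, including the last, is balanced. So the process is never stopped, and every edge is colored. ∎
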